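\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcounter{ap}
\newtheorem{teo}[ap]{Theorem}
\newtheorem{prop}[ap]{Proposition}
\newtheorem{lema}[ap]{Lemma}
\newtheorem{cor}[ap]{Corollary}
\newtheorem{rem}[ap]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}

\title{Primary torsion of Picard Jacobians over number fields of given degree}
\author{Claude}
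\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\ell$ be a prime and let $d\geq 1$ be an integer prime to $6$. We prove that the $\ell$-primary torsion of the Jacobian of a Picard curve over a number field of degree $d$ is bounded in terms of $\ell$ and $d$. For $\ell=3$, it suffices that $d$ be prime to $3$. In the other degrees, the bound holds for the Jacobians whose conjugates are pairwise nonisogenous. We also treat principally polarized abelian threefolds with multiplication by an arbitrary imaginary quadratic field. No hypothesis on the reduction is made.
\end{abstract}

\section{Introduction}

Let $\mathcal A\to T$ be an abelian scheme over a variety defined over a number field $F$, and let $\ell$ be a prime. The strong form of the $\ell$-primary torsion conjecture predicts that, for each $d\geq 1$, the groups
$$\mathcal A_t(K)[\ell^\infty],\qquad [K:F]=d,\quad t\in T(K),$$
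have bounded order. In \cite{Ma}, Manin proved this for elliptic curves and $d=1$. The theorem of Faltings on subvarieties of abelian varieties \cite{Fa} made it possible to study the points of degree $d$ of a curve through their traces in the Jacobian (cf.\ \cite{HS}), and in this way Frey \cite{Fr} reached every $d$. For elliptic curves, Merel \cite{Me} later removed the dependence on $\ell$. Cadoret and Tamagawa settled the conjecture for every abelian scheme over a curve, in \cite{CT1} for $d=1$ and in \cite{CT2} in general.

Much less is known when $\dim T\geq 2$. If $T$ is proper, reduction modulo a fixed prime gives a bound, and some other families split into families with one parameter. A classical family to which neither remark applies is that of the \emph{Picard curves}
$$y^3=f(x),\qquad f \text{ a separable polynomial of degree } 4.$$
They have genus three and depend on two moduli. Their Jacobians have multiplication by $\Z[\zeta_3]$ and are parametrized by a quotient of the complex ball. In \cite{DR1}, Dimitrov and Ramakrishnan combined Faltings' theorem with Rogawski's description of the Albanese variety to prove that certain Picard modular surfaces have finitely many points over each number field. In \cite{DR2}, they obtained an analogue of Manin's theorem for the corresponding threefolds, over a fixed number field and under a semistability hypothesis.

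Here, we let the field vary and we impose no condition on the reduction. Our main result reads as follows.

\begin{teo}\label{main}
Let $F$ be a number field, $\ell$ a prime and $d\geq 1$ an integer. Assume that $d$ is prime to $6$, or that $\ell=3$ and $d$ is prime to $3$. If $\ell\equiv 1\pmod 3$, assume also that $\sqrt{-3}\notin F$. Then, there is a constant $c=c(F,\ell,d)$ such that
$$|\Jac(X)(K)[\ell^\infty]|\leq c$$
for every extension $K/F$ of degree $d$ and every Picard curve $X$ over $K$.
\end{teo}

For $F=\Q$ and $d$ prime to $6$, all primes $\ell$ are allowed. The case $\ell=3$ is part of a statement about arbitrary imaginary quadratic fields. Let $M$ be such a field, with ring of integers $\cO$. By a \emph{Picard threefold} over a field $K\supset M$ we mean a principally polarized abelian threefold $A/K$ with an action of $\cO$ over $K$, of signature $(2,1)$ on the tangent space, such that the Rosati involution induces the conjugation of $\cO$.

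\begin{teo}\label{main2}
Let $F\supset M$ be a number field and let $d\geq 1$ be any integer. Let $N_d$ be the product of the primes that ramify in $M$ and of the inert primes $p$ such that $p+1$ divides $d$. Then, there is an integer $k$ such that no Picard threefold over an extension $K/F$ of degree dividing $d$ has a $K$-rational point of order $N_d^k$.
\end{teo}

The conditions on $d$ are caused only by the varieties that are isogenous to one of their conjugates. Indeed, the proof also gives the next result.

\begin{prop}\label{main3}
Let $F$, $\ell$ and $d$ be arbitrary. The order of $\Jac(X)(K)[\ell^\infty]$ is bounded as $X$ runs over the Picard curves over extensions $K/F$ of degree $d$ such that the $d$ conjugates of $\Jac(X)$ over $F$ are pairwise nonisogenous over $\Qb$, and such that $\sqrt{-3}\notin K$ if $\ell\equiv 1\pmod 3$.
\end{prop}

We do not obtain the conjecture for all Picard curves in the cases excluded in Theorem \ref{main}. Our bounds depend on $\ell$ and are not effective.

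The proof has three steps. A sequence of counterexamples has a limit, which by \cite{CT2} is a generic point of a Picard modular surface. As Elkies does for $K$-curves in \cite{El}, we descend to the field of moduli of its isogeny class, and this produces a compact group $H$ of Hecke symmetries. Next, Faltings' theorem and a monodromy argument show that $H$ fixes few differentials of the first kind. Finally, we construct many such differentials by means of the Weil representation.

\section{Preliminary results}

All number fields are taken inside $\Qb\subset\C$. We denote by $\mu$ the group of roots of unity of $M$ and by $\A$ the ring of finite adeles of $\Q$. We put $M_p=M\otimes\Q_p$. The groups of elements of norm one in $M$, $M_p$ and $M\otimes\A$ are $M^1$, $M_p^1$ and $M^1_\A$. Note that $M^1$ is discrete in $M^1_\A$, that the quotient is compact, and that $M^1$ meets the maximal compact subgroup of $M_\A^1$ in $\mu$. All characters are continuous.

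The homology $\Lambda=H_1(A,\Z)$ of a complex Picard threefold is a self-dual hermitian $\cO$-lattice, indefinite of rank three. Put $V=\Lambda\otimes\Q$, let $\U$ and $\SU$ be its unitary and special unitary groups, and let $G$ be the adjoint group. Since the rank is odd, the multiplier of a similitude is a norm. Hence $G(\Q)=\U(\Q)/M^1$ and $G_p:=G(\Q_p)=\U(\Q_p)/M_p^1$.

Let $\B$ be the complex ball attached to $V$. For $N\geq 3$, the principal congruence subgroup $\Gamma(N)\subset\U(\Lambda)$ is torsion-free and lies in $\SU(\Q)$. The surface $Y(N)=\Gamma(N)\backslash\B$ is a connected component of the fine moduli space over $\Qb$ of Picard threefolds with level $N$ structure. We put
$$\cR=\bigcup_N\Qb(Y(N)).$$
The group $\U(\Q)$ acts on this field by $(\gamma f)(z)=f(\gamma^{-1}z)$. By strong approximation, its closure in $\U(\A)$ is $\cU=\{g:\det g\in M^1\}$, and the closure of $\Gamma(N)$ is the principal congruence subgroup $C(N)$ of $\SU(\A)$. The action extends by continuity to a faithful action of
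$$\cG=\cU/M^1$$
on $\cR$, and $C(N)=\Gal(\cR/\Qb(Y(N)))$. For $h\in\cG$ and $H\subset\cG$, we write $h_p$ and $H_p$ for their images in $G_p$.

Let $\Omega\subset\Omega^1_{\cR/\Qb}$ be the space of differentials of the first kind, i.e.\ those that are regular on a smooth projective model of some $Y(N)$.

\begin{lema}\label{alb}
Let $H\subset\cG$ be a compact subgroup and let $W\subset\Omega^H$ be a subspace of finite dimension. There are an abelian variety $B/\Qb$ and a point $\beta\in B(\cR^H)$ such that $W\subset\beta^*H^0(B,\Omega^1_B)$. In particular, $\Omega^{C(N)}$ has finite dimension.
\end{lema}

\noindent{\bf Proof.} Choose $N'$ such that $W$ consists of differentials of the first kind on $Y(N')$. Let $\alpha\in B(\Qb(Y(N')))$ be an Albanese map of a smooth projective model, and put $\beta=\sum h\alpha$, where $h$ runs over the finite set $H/(H\cap C(N'))$. If $\alpha^*w\in W$, then $\beta^*w$ is a nonzero multiple of $\alpha^*w$. For $H=C(N)$, this shows that the elements of $\Omega^H$ are of the first kind on $Y(N)$. \hfill $\Box$

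\vskip 0.2cm
Fix a number field $F\supset M$, an integer $d\geq1$ and a finite nonempty set $S$ of primes. We call \emph{bad sequence} a sequence of Picard threefolds $A_k$, over extensions $K_k/F$ of degree dividing $d$, such that $A_k(K_k)$ contains a submodule isomorphic to $\cO/\ell^k\cO$ for every $\ell\in S$. Until the end of Section 3, we assume that a bad sequence is given.

Choose a nonprincipal ultrafilter on the indices $k$. The ultrapower of $\Qb$ is algebraically closed and has the cardinality of the continuum, so we can identify it with $\C$ over $\Qb$. It contains the ultrapower $F^*$ of $F$ and the ultraproduct $K^*$ of the $K_k$, and $[K^*:F^*]$ divides $d$. All the $A_k$ are fibres, at points $t_k\in T(K_k)$, of a single family over a scheme $T$ of finite type: one takes the scheme of linearly rigidified threefolds of \cite[\S7.2]{Mu} and adds the action of $\cO$. For Jacobians of Picard curves we take instead the space of monic separable quartics, which is possible because a change of variables over $K_k$ makes $f$ monic. The $t_k$ define a point of $T(K^*)$, whose fibre is a Picard threefold $A/K^*$. From now on, $\Lambda=H_1(A(\C),\Z)$ and $z\in\B$ is the period point of $A$. We put
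$$\cF=F^*\,\Qb,\qquad L=K^*\,\Qb.$$
Since $\cF/F^*$ is Galois, $[L:\cF]$ divides $d$.\begin{lema}\label{falt}
Let $B/\Qb$ be an abelian variety and let $b\in B(\cF)$. The rank of the $\Qb$-linear map $b^*\colon H^0(B,\Omega^1_B)\to\Omega^1_{\C/\Qb}$ is at most the transcendence degree of $\Qb(b)$ over $\Qb$.
\end{lema}

\noindent{\bf Proof.} Let $Z\subset B$ be the smallest subvariety over $\Qb$ containing $b$. Choose a number field $F'\supset F$ over which $B$ and $Z$ are defined and such that $b$ is rational over $F^*F'$, which is the ultrapower of $F'$. Then, $b$ is represented by a sequence of points of $Z(F')$. Hence $b$ lies in the Zariski closure of $Z(F')$, and this closure is $Z$. By \cite{Fa}, an irreducible subvariety of an abelian variety with dense points over a number field is a translate of an abelian subvariety. Thus, the restrictions to $Z$ of the invariant differentials span a space of dimension $\dim Z$. \hfill $\Box$

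\begin{lema}\label{gen}
The image of $z$ in $Y(N)$ is generic over $\Qb$. Therefore, evaluation at $z$ is an embedding $x\colon\cR\to\overline L\subset\C$.
\end{lema}

\noindent{\bf Proof.} Over the field $K_k(A_k[3])$, which has bounded degree, $A_k$ is the fibre of the universal family at a point $s_k$ of the Siegel moduli space of level $3$. If the statement were false, the limit of the $s_k$ would lie on a curve defined over a number field, and so would infinitely many $s_k$. This contradicts \cite[Corollary 1.2]{CT2}, according to which the fibres of an abelian scheme over a curve have bounded $\ell$-primary torsion over the extensions of bounded degree. \hfill $\Box$

\vskip 0.2cm
Let $\rho_0\colon\Gal(\overline L/L)\to\U(\Lambda\otimes\widehat\Z)$ be the representation on the torsion points of $A$. An element $\sigma$ of this Galois group composes the level $N$ structure of $A$ with $\rho_0(\sigma)$. Since $\sigma$ fixes $\Qb$, the resulting point still lies on the component $Y(N)$, which means that $\rho_0(\sigma)$ is congruent modulo $N$ to an element of $\U(\Lambda)$. Hence
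$$\rho_0(\sigma)\in\cU,\qquad\det\rho_0(\sigma)\in\mu,\qquad\sigma\circ x=x\circ\rho_0(\sigma).$$
Now consider the group
$$\Sigma=\{\sigma\in\Gal(\overline L/\cF):\ \sigma\circ x=x\circ\rho(\sigma)\text{ for some }\rho(\sigma)\in\cG\}.$$
The element $\rho(\sigma)$ is unique, and $\rho\colon\Sigma\to\cG$ is a homomorphism that extends the one induced by $\rho_0$. We put
$$m=[\Sigma:\Gal(\overline L/L)],\qquad H=\rho(\Sigma),\qquad H'=\rho(\Gal(\overline L/L)).$$
The integer $m$ divides $d$, and $[H:H']$ divides $m$. In particular, $H$ is compact. We say that a compact subgroup of $G_\ell$ is \emph{virtually unipotent} if it has an open subgroup consisting of unipotent elements.

\begin{lema}\label{group}
The following assertions hold:
\begin{itemize}
\item[{\rm (i)}] For $\ell\in S$, the image of $\rho_0$ fixes a vector $e\in V\otimes\Q_\ell$ that generates a free $M_\ell$-module, and $H_\ell$ is virtually unipotent.
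\item[{\rm (ii)}] For an inert prime $p$, the size of the $H_p$-orbit of $\Lambda_p=\Lambda\otimes\Z_p$ divides $m$.
\end{itemize}
\end{lema}

\noindent{\bf Proof.} For each $j$, the points of $A(K^*)$ with annihilator $\ell^j\cO$ form a finite nonempty set. An element $e$ of the inverse limit of these sets is fixed by the Galois group of $K^*$. This group multiplies the hermitian form by the cyclotomic character, which has infinite image because the algebraic numbers in $K^*$ have bounded degree. Hence $e$ is isotropic. An element of $\SU(\Q_\ell)$ that fixes $e$ acts trivially on the three quotients of the flag $M_\ell e\subset e^\perp\subset V\otimes\Q_\ell$. Since $\det\rho_0$ has finite image, (i) follows. Part (ii) holds because $H'$ stabilizes $\Lambda_p$. \hfill $\Box$

\section{Conjugate points}

Let $\sigma_1,\dots,\sigma_s$ be representatives of $\Gal(\overline L/\cF)/\Sigma$ and put $x_i=\sigma_i\circ x$. By the definition of $\Sigma$,
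\begin{equation}\label{distinct}
x_j\notin x_i\circ\cG\quad\text{for } i\neq j.
\end{equation}
Given $N\geq3$, let $E\subset\C$ be the compositum of the fields $x_i(\Qb(Y(N)))$. The formula $\sigma\circ x_i=x_i\circ\rho_i(\sigma)$ defines homomorphisms $\rho_i\colon\Gal(\overline E/E)\to C(N)$. We show that they are independent at $S$. The argument is of a type that is familiar in the study of monodromy groups (cf.\ \cite{An}).

\begin{lema}\label{indep}
The image of $(\rho_1,\dots,\rho_s)$ in $\prod_{\ell\in S}\SU(\Q_\ell)^s$ is open.
\end{lema}

\noindent{\bf Proof.} Let $Z/\Qb$ be a smooth variety with function field $E$ on which the $x_i$ define dominant morphisms $p_i\colon Z\to Y(N)$. Let $\eta\in Z(\C)$ be the point given by $E\subset\C$, and choose $z_i\in\B$ above $p_i(\eta)$. Composing $x_i$ with an element of $C(N)$, we may assume that $x_i$ is the evaluation at $z_i$. The image in the statement is then the closure of the image $\Delta\subset\Gamma(N)^s$ of $\pi_1(Z(\C),\eta)$. Each projection of $\Delta$ has finite index in $\Gamma(N)$, so it is Zariski dense in $\SU$.

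We claim that $\Delta$ is Zariski dense in $\SU^s$. Let $\mathfrak g$ be the Lie algebra of $\SU$. A subalgebra of $\mathfrak g^s$ that surjects onto every pair of factors is $\mathfrak g^s$. Hence, if the claim fails, Goursat's lemma gives $i\neq j$ and an automorphism $\alpha$ of $\mathfrak g$ over $\Q$ that intertwines the adjoint actions of the $i$-th and $j$-th projections of $\Delta$. Now $\mathfrak g$ underlies a variation of Hodge structure of weight zero on $Y(N)$, and $\alpha$ is a flat section of $\operatorname{Hom}(p_i^*\mathfrak g,p_j^*\mathfrak g)$. Both local systems are absolutely irreducible, so the flat sections form a line. By the theorem of the fixed part \cite[\S4.1]{De}, this line is a Hodge substructure at every point, necessarily of type $(0,0)$.

Thus, as an automorphism of $G$, $\alpha$ sends the Hodge cocharacter of $z_i$ to that of $z_j$. These two cocharacters lie in the same one of the two minuscule conjugacy classes of $\mathrm{PGL}_3(\C)$, and an outer automorphism exchanges the two classes. Therefore $\alpha$ is inner, it is given by some $\gamma\in G(\Q)$, and $z_j=\gamma z_i$. This contradicts (\ref{distinct}) and proves the claim.

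For $\ell\in S$, the closure of $\Delta$ in $\SU(\Q_\ell)^s$ is a compact $\ell$-adic Lie group. Its Lie algebra is an ideal by the claim, and it has a nonzero projection on each factor. So this closure is open. Finally, a closed subgroup of a product of pro-$\ell$ groups, for distinct primes $\ell$, is the product of its projections. \hfill $\Box$

\vskip 0.2cm
Let $\A^S$ be the ring of finite adeles away from $S$.

\begin{prop}\label{finite}
For every open subgroup $C^S$ of $\SU(\A^S)$, the space $\Omega^H\cap\Omega^{C^S}$ has finite dimension.
\end{prop}

\noindent{\bf Proof.} For $\omega\in\Omega$, put $\Tr\omega=\sum_i x_i(\omega)\in\Omega^1_{\C/\Qb}$. Let $W\subset\Omega^H$ have finite dimension, and take $B$ and $\beta$ as in Lemma \ref{alb}. The point $x(\beta)$ is fixed by $\Sigma$, so
$$b=x_1(\beta)+\dots+x_s(\beta)\in B(\cF).$$
For an invariant differential $w$ on $B$, we have $b^*w=\Tr(\beta^*w)$. The field $\Qb(b)$ has transcendence degree at most $2s$, and Lemma \ref{falt} gives $\dim\Tr(W)\leq2s$. Hence $\dim\Tr(\Omega^H)\leq2s$.

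Choose $N$ such that the part of $C(N)$ away from $S$ lies in $C^S$. The space $\Tr(\Omega^H)$ is contained in $\Omega^1_{\overline E/\Qb}$ and has finite dimension, so it is fixed pointwise by an open subgroup $\Theta$ of $\Gal(\overline E/E)$. By Lemma \ref{indep}, there is an open subgroup $C_S\subset\prod_{\ell\in S}\SU(\Q_\ell)$ such that, for each $g\in C_S$, some $\sigma\in\Theta$ has image $(g,1,\dots,1)$. For $\omega\in\Omega^H\cap\Omega^{C^S}$ we get
$$0=\sigma(\Tr\omega)-\Tr\omega=x_1(g\omega-\omega).$$
An embedding of fields of characteristic zero is injective on differentials, so $g\omega=\omega$. Our space is thus fixed by $C_SC^S$, which contains some $C(N')$, and Lemma \ref{alb} applies. \hfill $\Box$

\section{Invariant differentials}

We recall how Weil representations occur in the cohomology of Picard modular surfaces. That theta series give differentials of the first kind goes back to Kazhdan and Shimura (cf.\ \cite{Sh}). We need the precise form due to Gelbart and Rogawski \cite{GR}, with the conventions of \cite[\S4 and Appendix D]{Liu}.

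Let $\cH$ be the limit of the spaces $H^1(\cdot,\C)$ of smooth compactifications of the surfaces $\U(\Q)\backslash\B\times\U(\A)/C$, where $C$ runs over the small open compact subgroups of $\U(\A)$. The components of such a surface are indexed by $M^1_\A/M^1\det C$. Restriction to the identity component is a $\cU$-equivariant map
$$\operatorname{res}\colon\cH\longrightarrow(\Omega\otimes\C)\oplus\overline{(\Omega\otimes\C)}.$$

Fix a unitary Hecke character $\lambda$ of $M$, with $\lambda_\infty(z)=(z/|z|)^{\pm1}$, whose restriction to the ideles of $\Q$ is the quadratic character of $M$. We can take $\lambda$ unramified outside the discriminant, because the conditions that it must satisfy on $\widehat\Z^\times$ and on $\mu$ agree on $-1$. For each $p$, let $\varepsilon_p$ be a class modulo norms of invertible elements of trace zero in $M_p$. There are two such classes when $p$ does not split. These data define the Weil representation $\omega_p$ of $\U(\Q_p)$, attached to the symplectic form $\langle v,w\rangle=\operatorname{tr}(\varepsilon_p(v,w))$ and to the standard additive character $\psi$, of conductor $\Z_p$. We denote by $\omega_p(\chi_p)$ its maximal quotient with central character $\chi_p$. If $p$ does not split, the centre is compact and $\omega_p=\bigoplus\omega_p(\chi_p)$. We use the following facts.

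\begin{itemize}
\item[(W1)] Assume that the $\varepsilon_p$ come from an element of $M$ whose imaginary part has a certain sign, determined by $\lambda_\infty$. Then, for every character $\chi$ of $M^1_\A/M^1$, the representation $\omega(\chi)=\bigotimes'\omega_p(\chi_p)$ is irreducible and occurs in $\cH$ (\cite[Proposition 4.13]{Liu}).
\item[(W2)] If $p=\mathfrak p\overline{\mathfrak p}$ splits, $\omega_p(\chi_p)$ is the representation of $\mathrm{GL}_3(\Q_p)$ unitarily induced from the character $(\lambda_{\mathfrak p}\circ\det)\boxtimes\chi_p\lambda_{\mathfrak p}^{-2}$ of a parabolic subgroup of type $(2,1)$ (\cite[\S2.6]{GR}, \cite[\S D.1]{Liu}).
\item[(W3)] If $p$ is inert, $\omega_p(1)$ is irreducible of infinite dimension. For one of the two classes $\varepsilon_p$, which is the class of the units for almost all $p$, it has a nonzero vector fixed by $\U(\Lambda_p)$ (\cite[\S5.1]{GR}).
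\end{itemize}

At the inert primes we choose $\varepsilon_p$ as in (W3). At the ramified primes we choose the classes so that (W1) applies, which is possible by the product formula for the norm residue symbol.

\begin{lema}\label{res}
The map $\operatorname{res}$ is injective on $\Pi=\bigoplus_\chi\omega(\chi)\subset\cH$.
\end{lema}

\noindent{\bf Proof.} A character $\xi$ of $M^1_\A/M^1$ is a function on the set of components, and multiplication by $\xi$ twists the representations in $\cH$ by $\xi\circ\det$. If $v\in\Pi$ is fixed by $C$ and $\operatorname{res}(v)=0$, then $\sum\xi v=0$, the sum being over the $\xi$ that are trivial on $\det C$. By (W2), at almost all split primes, a constituent of $\xi\Pi$ has exactly one Satake parameter of absolute value $p^{1/2}$, namely $\xi_p(p)\lambda_{\mathfrak p}(p)p^{1/2}$. By Chebotarev's theorem these numbers determine $\xi$. So the spaces $\xi\Pi$ are in direct sum, and $v=0$. \hfill $\Box$

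\vskip 0.2cm
For a character $\xi_p$ of $M_p^1$, the representation
$$\pi_p(\xi_p)=\omega_p(\xi_p^3)\otimes(\xi_p^{-1}\circ\det)$$
is trivial on the centre, so it is a representation of $G_p$. For a character $\xi$ of $M^1_\A/M^1$, the product $\pi(\xi)=\bigotimes'\pi_p(\xi_p)$ agrees on $\cU$ with $\omega(\xi^3)$. First, we look at the unramified primes.

\begin{lema}\label{unr}
Let $J\subset G_p$ be a compact subgroup.
\begin{itemize}
\item[{\rm (i)}] If $p$ splits, $J$ is open and $\xi_p$ is unramified, then $\pi_p(\xi_p)^J\neq0$.
\item[{\rm (ii)}] If $p$ is inert and $p+1$ does not divide the size of the $J$-orbit of $\Lambda_p$, then $\pi_p(1)^J\neq0$.
\end{itemize}
\end{lema}

\noindent{\bf Proof.} In (i), the representation is induced from an unramified character of a parabolic subgroup $P\subset G_p$. This character is trivial on the compact group $P\cap J$. Hence, there is a nonzero $J$-invariant function with support $PJ$.

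For (ii), consider the Bruhat--Tits tree of $G_p$. Its vertices are of two kinds. Those of the first kind are the self-dual lattices $\Lambda'=g\Lambda_p$, and to each of them we attach the vector $v_{\Lambda'}=gv$, where $v$ is given by (W3). A vertex of the second kind has $p+1$ neighbours, all of the first kind, and its stabilizer permutes them doubly transitively. The group $J$ fixes a vertex $y$. If $y$ is of the first kind, we take $v_y$.

Otherwise, $J$ is not transitive on the set $\mathcal N$ of neighbours of $y$. Indeed, if it were, the first step of the path from $y$ would map the orbit of $\Lambda_p$ onto $\mathcal N$ with fibres of equal size. Under the stabilizer of $y$, the space $\C[\mathcal N]$ is the sum of the constants and of a nontrivial irreducible representation. The map $\Lambda'\mapsto v_{\Lambda'}$ does not vanish on the latter. If it did, $v_{\Lambda'}$ would be fixed by the stabilizers of $y$ and of $\Lambda'$, which generate $G_p$, against (W3). So its kernel consists of constant functions. Therefore, the sum of the $v_{\Lambda'}$ over a $J$-orbit in $\mathcal N$ is nonzero. \hfill $\Box$

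\vskip 0.2cm
Next, we treat the primes of $S$.

\begin{lema}\label{unip}
Let $J\subset G_\ell$ be compact and virtually unipotent. Then, its unipotent elements form an open normal subgroup $J^u$. Let $\kappa$ be a character of $J/J^u$, and let $n(\xi_\ell)$ be the dimension of the $\kappa$-eigenspace of $J$ in $\pi_\ell(\xi_\ell)$.
\begin{itemize}
\item[{\rm (i)}] If $\ell$ splits, $n(\xi_\ell)$ is infinite for every $\xi_\ell$.
\item[{\rm (ii)}] If $\ell$ does not split and $\xi_0$ is a character of $\mu$, the sum of the $n(\xi_\ell)$ over the characters $\xi_\ell$ extending $\xi_0$ is infinite.
\end{itemize}
\end{lema}

\noindent{\bf Proof.} The group $J$ normalizes an open subgroup $J_1\subset J$ consisting of unipotent elements. By the theorem of Borel and Tits \cite[\S3]{BT}, there is a parabolic subgroup $P\subset G_\ell$, possibly equal to $G_\ell$, that contains $J$ and whose unipotent radical $R$ contains $J_1$. Let $\tau$ be the projection of $P$ onto a Levi factor. Then, $\Phi=\tau(J)$ is finite and $J^u=J\cap R$. We regard $\kappa$ as a character of $\Phi$. Choose $t$ in the centre of the Levi factor such that $t^{-j}rt^j\to1$ for $r\in R$. Then $t^{-j}ht^j\to\tau(h)$, uniformly for $h\in J$. Since vectors have open stabilizers, for large $j$ the element $t^j$ sends any given finite set of $\kappa$-eigenvectors of $\Phi$ to $\kappa$-eigenvectors of $J$. So we may assume that $J=\Phi$ is finite.

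In the split case, $\pi_\ell(\xi_\ell)$ is the space of locally constant sections of an equivariant line bundle on a projective plane over $\Q_\ell$. The group $\Phi$ acts freely on a dense open subset of this plane, and (i) follows.

Assume that $\ell$ does not split. Let $\widetilde\Phi\subset\U(\Q_\ell)$ be the inverse image of $\Phi$. It is compact, and its normal subgroup $\Phi^1=\{g\in\widetilde\Phi:\det g\in\mu\}$ is finite. We claim that $\omega_\ell$ contains infinitely many copies of the regular representation of $\Phi^1$. The Heisenberg group acts on the space of $\omega_\ell$ by operators $\varrho(w)$, for $w\in V\otimes\Q_\ell$, such that
$$\omega_\ell(g)\varrho(w)=\varrho(gw)\omega_\ell(g),\qquad\varrho(w)\varrho(w')=\psi(\langle w,w'\rangle)\varrho(w')\varrho(w).$$
Take a vector $v\neq0$ and a $\Phi^1$-stable lattice $\mathcal L$ such that $\varrho(\mathcal L)$ fixes $v$. Take also $w$ with trivial stabilizer in $\Phi^1$. The vector $\omega_\ell(g)\varrho(\ell^{-i}w)v$ is an eigenvector of $\varrho(\mathcal L)$ with character $\psi(\langle\,\cdot\,,\ell^{-i}gw\rangle)$. For $g\in\Phi^1$ and $i$ large enough, these characters are pairwise distinct. So the vectors are independent, and the claim follows.

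Hence, the eigenspace $W$ of $\Phi^1$ for the character $\kappa\cdot(\xi_0\circ\det)$ has infinite dimension. It is stable under $\widetilde\Phi$, and the action on $W\otimes\kappa^{-1}$ factors through the compact abelian group $\det\widetilde\Phi$. So $W$ has a basis of eigenvectors of $\widetilde\Phi$, with characters $\kappa\cdot(\xi_\ell\circ\det)$, where $\xi_\ell$ agrees with $\xi_0$ on $\mu\cap\det\widetilde\Phi$. Each $\xi_\ell$ extends to a character of $M_\ell^1$ equal to $\xi_0$ on $\mu$. The corresponding vectors have central character $\xi_\ell^3$, and they are $\kappa$-eigenvectors in $\pi_\ell(\xi_\ell)$. \hfill $\Box$

\begin{prop}\label{infinite}
Let $H\subset\cG$ be a compact subgroup and let $S$ be a finite nonempty set of primes. Assume that $H_\ell$ is virtually unipotent for $\ell\in S$ and that, for each inert prime $p\notin S$, the size of the $H_p$-orbit of $\Lambda_p$ is not divisible by $p+1$. Assume also one of the following conditions:
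\begin{itemize}
\item[{\rm (a)}] The set $S$ contains all the ramified primes.
\item[{\rm (b)}] We have $M=\Q(\sqrt{-3})$ and $S=\{\ell\}$ with $\ell\neq3$. For some $\xi_3$, there is an $H_3$-stable line in $\pi_3(\xi_3)$ on which every $h\in H$ with $h_\ell$ unipotent acts trivially.
\end{itemize}
Then, $\Omega^H\cap\Omega^{C^S}$ has infinite dimension for some open subgroup $C^S$ of $\SU(\A^S)$.
\end{prop}

\noindent{\bf Proof.} For $\ell\in S$, we apply Lemma \ref{unip} to $J=H_\ell$. In case (a), we take $\kappa$ and $\xi_0$ trivial. In case (b), the character of $H$ on the given line factors through $H_\ell/H_\ell^u$. We take its inverse as $\kappa$, and we put $\xi_0=\xi_3^{-1}|_\mu$.

Let $\Xi$ be the set of characters of $M^1_\A/M^1$ that are trivial on the maximal compact subgroup of $M_p^1$ for all unramified $p\notin S$ and, in case (b), have the given component at $3$. A character of the maximal compact subgroup of $M^1_\A$ extends to $M^1_\A/M^1$ as soon as it is trivial on $\mu$. By our choice of $\xi_0$, Lemma \ref{unip} yields
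\begin{equation}\label{sum}
\sum_{\xi\in\Xi}\ \prod_{\ell\in S}n(\xi_\ell)=\infty.
\end{equation}

For $\xi\in\Xi$ and $p\notin S$, we choose a nonzero vector $v_p\in\pi_p(\xi_p)$ as follows. If $p$ splits, we fix an open compact subgroup containing $H_p$ and use Lemma \ref{unr} (i). If $p$ is inert, we use Lemma \ref{unr} (ii). In case (b), $v_3$ spans the given line. For almost all $p$, the group $H_p$ lies in the image of $\U(\Lambda_p)$, and there we take the spherical vector. The product of the $v_p$ is fixed by an open subgroup $C^S$ that does not depend on $\xi$. Its product with $\kappa$-eigenvectors at the primes of $S$ is a vector of $\pi(\xi)$ fixed by $H$.

Thus, $H$ and $C^S$ fix a subspace of $\omega(\xi^3)$ of dimension at least $\prod_{\ell\in S}n(\xi_\ell)$. Only finitely many elements of $\Xi$ have a given cube. By (\ref{sum}), they fix a subspace of infinite dimension of $\Pi$, and Lemma \ref{res} finishes the proof. \hfill $\Box$

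\section{Ramified case}

\noindent{\bf Proof of Theorem \ref{main2}.} Let $S$ be the set of primes dividing $N_d$. None of them splits in $M$. So, for $\ell\in S$, the $\cO$-module generated by a point of order $\ell^{k+1}$ contains $\cO/\ell^k\cO$. If the theorem were false, there would be a bad sequence. By Lemma \ref{group} and the definition of $N_d$, its group $H$ would satisfy the hypotheses of Proposition \ref{infinite}, with condition (a). This contradicts Proposition \ref{finite}. \hfill $\Box$

\vskip 0.2cm
When $N_d$ is prime, we get a bound for the $N_d$-primary torsion. For $M=\Q(\sqrt{-3})$, every inert prime has $3\mid p+1$, and for $M=\Q(i)$ it has $4\mid p+1$. The automorphism $(x,y)\mapsto(x,\zeta_3y)$ of a Picard curve, or its inverse, makes the Jacobian a Picard threefold. The same holds for the automorphism $(x,y)\mapsto(-x,iy)$ of a genus three curve $y^2=xg(x^2)$. Since $[KM:FM]$ divides $[K:F]$, we arrive at the following statement, which contains Theorem \ref{main} for $\ell=3$.

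\begin{cor}\label{three}
Let $F$ be a number field and let $K$ run over its extensions of degree $d$.
\begin{itemize}
\item[{\rm (i)}] If $3\nmid d$, the order of $\Jac(X)(K)[3^\infty]$ is bounded for the Picard curves $X/K$.
\item[{\rm (ii)}] If $4\nmid d$, the order of $\Jac(X)(K)[2^\infty]$ is bounded for the genus three curves $X\colon y^2=xg(x^2)$ over $K$.
\end{itemize}
\end{cor}

\section{Unramified case}

Now $M=\Q(\sqrt{-3})$ and $\ell\neq3$. The torsion gives no information at the prime $3$, and we have to use that our threefolds are Jacobians of Picard curves.

The fundamental group of the space $T$ of monic separable quartics is the braid group on four strands. It acts on $\Lambda$ by the reduced Burau representation at a primitive cube root of unity $\zeta$. The standard generators act as complex reflections of order $6$ and determinant $-\zeta$, and the full twist acts as the scalar $\zeta$ (cf.\ \cite{Mc}). Let $\Gamma_P\subset\U(\Lambda)$ be the image of this representation.

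\begin{lema}\label{theta}
For some $\xi_3$, the representation $\pi_3(\xi_3)$ contains a line stable under $\U(\Lambda_3)$ on which $\Gamma_P$ acts by a power of the determinant.
\end{lema}

\noindent{\bf Proof.} Since $3$ is a norm, we can represent $\varepsilon_3$ by a generator of the inverse different. The lattice $\Lambda_3$ is then self-dual for $\psi(\langle\,,\rangle)$. As the residue characteristic is odd, the vectors of $\omega_3$ fixed by $\varrho(\Lambda_3)$ form a line. The group $\U(\Lambda_3)$ acts on it by a character $\vartheta$.

The standard generators of the braid group are conjugate. Hence, every character of $\Gamma_P$ is determined by its value on one reflection of order $6$, and it is a power of the determinant. This applies to $\vartheta$. In particular, $\vartheta$ is trivial on the scalar $\zeta$, which generates the $3$-torsion of $M_3^1$. So the restriction of $\vartheta$ to the centre is the cube of a character $\xi_3$. Our line lies in $\pi_3(\xi_3)$, where $\Gamma_P$ acts on it by a character, that is, again by a power of the determinant. \hfill $\Box$

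\begin{prop}\label{six}
If a bad sequence for $S=\{\ell\}$ consists of Jacobians of Picard curves, then its integer $m$ is not prime to $6$.
\end{prop}

\noindent{\bf Proof.} Assume that $m$ is prime to $6$. By Proposition \ref{finite}, it is enough to check the hypotheses of Proposition \ref{infinite}. Those at $\ell$ and at the inert primes follow from Lemma \ref{group}, so only condition (b) remains.

A compact subgroup of $\U(\Q_3)$ fixes a vertex of the Bruhat--Tits tree. The stabilizer of a vertex is an extension of $\mathrm O_3(\F_3)$, or of $\mathrm{SL}_2(\F_3)\times\{\pm1\}$, by a pro-$3$ group. Thus, the index of an open subgroup of $H_3$ involves only the primes $2$ and $3$. Since $[H:H']$ divides $m$, we obtain $H_3=H_3'$. So $H_3$ stabilizes $\Lambda_3$, and $H$ acts on the line of Lemma \ref{theta} by a character $\kappa_3$ whose order divides a power of $6$.

The threefold $A$ comes from a point of $T(L)$, and $L\supset\Qb$. Hence $\rho_0$ takes values in the closure of $\Gamma_P$, and $\kappa_3\circ\rho$ is a power of $\det\rho_0$ on $\Gal(\overline L/L)$. Let $H^u$ be the normal subgroup of the $h\in H$ such that $h_\ell$ is unipotent. Suppose that $\sigma\in\Gal(\overline L/L)$ and $\rho(\sigma)\in H^u$. The $\ell$-component of $\rho_0(\sigma)$ is a scalar multiple of a unipotent element, and the scalar is $1$ because $e$ is fixed. So $\det\rho_0(\sigma)=1$. This shows that $\kappa_3$ is trivial on $H^u\cap H'$. The index of this group in $H^u$ is $[H^uH':H']$, which is prime to $6$. Therefore, $\kappa_3$ is trivial on $H^u$, as required. \hfill $\Box$

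\vskip 0.2cm
\noindent{\bf Proof of Theorem \ref{main}.} By Corollary \ref{three}, we may assume that $\ell\neq3$ and that $d$ is prime to $6$. If the statement fails, for each $k$ there is a Picard curve over an extension $K_k/F$ of degree $d$ whose Jacobian $A_k$ has a rational point $P_k$ of order $\ell^{k+1}$. If $\ell$ does not split in $M$, the module $\cO P_k$ contains $\cO/\ell^k\cO$. If $\ell$ splits, then $M\not\subset K_k$, because $M\not\subset F$ and $d$ is odd. In this case, an element of $\Gal(\Qb/K_k)$ that is nontrivial on $M$ shows that the annihilator of $P_k$ in $\cO$ is stable under conjugation, so it is $\ell^{k+1}\cO$. In both cases, the $A_k$ over the extensions $K_kM/FM$ form a bad sequence for $S=\{\ell\}$. Since $m$ divides $d$, this contradicts Proposition \ref{six}. \hfill $\Box$

\vskip 0.2cm
\noindent{\bf Proof of Proposition \ref{main3}.} If the statement fails, we obtain in the same way a bad sequence for $S=\{\ell\}$, where now $\ell=3$ is allowed. We rename $FM$ and $K_kM$ as $F$ and $K_k$. The conjugates of $A_k$ over $F$ are still pairwise nonisogenous. Let $\sigma\in\Sigma$. Its restriction to $K^*$ is the ultraproduct of $F$-embeddings $\sigma_k\colon K_k\to\Qb$. The period point of $\sigma A$ lies in the $\U(\Q)$-orbit of $z$, so there is an isogeny $\sigma A\to A$. The isogenies whose graph has a given degree form a scheme of finite type over $T\times T$. Hence, $\sigma_kA_k$ is isogenous to $A_k$ for all $k$ in a set of the ultrafilter, and for these $k$ the embedding $\sigma_k$ is the inclusion. So $\sigma$ fixes $L$, and $m=1$. For $\ell\neq3$, this contradicts Proposition \ref{six}. For $\ell=3$, Proposition \ref{infinite} applies with condition (a), against Proposition \ref{finite}. \hfill $\Box$

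\begin{rem}
The degree is used at two points. When $3\mid d$, the group $H_2$ may permute transitively the three neighbours of a vertex of the second kind, and then Lemma \ref{unr} gives no invariant vector. When $d$ is even and $\ell\neq3$, the argument of Proposition \ref{six} no longer shows that $\kappa_3$ is trivial on $H^u$. We do not know how to handle these two situations.
\end{rem}

\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e. Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part. {\em Compositio Math.}, 82:1--24, 1992.

\bibitem{BT} A. Borel and J. Tits. \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs. I. {\em Invent. Math.}, 12:95--104, 1971.

\bibitem{CT1} A. Cadoret and A. Tamagawa. Uniform boundedness of $p$-primary torsion of abelian schemes. {\em Invent. Math.}, 188:83--125, 2012.

\bibitem{CT2} A. Cadoret and A. Tamagawa. A uniform open image theorem for $\ell$-adic representations, II. {\em Duke Math. J.}, 162:2301--2344, 2013.

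\bibitem{De} P. Deligne. Th\'eorie de Hodge, II. {\em Publ. Math. IH\'ES}, 40:5--57, 1971.

\bibitem{DR1} M. Dimitrov and D. Ramakrishnan. Arithmetic quotients of the complex ball and a conjecture of Lang. {\em Doc. Math.}, 20:1185--1205, 2015.

\bibitem{DR2} M. Dimitrov and D. Ramakrishnan. Uniform irreducibility of Galois action on the $\ell$-primary part of abelian $3$-folds of Picard type. Preprint.

\bibitem{El} N. D. Elkies. On elliptic $K$-curves. In {\em Modular curves and abelian varieties}, Progr. Math. 224, pages 81--91. Birkh\"auser, 2004.

\bibitem{Fa} G. Faltings. The general case of S. Lang's conjecture. In {\em Barsotti Symposium in Algebraic Geometry}, pages 175--182. Academic Press, 1994.

\bibitem{Fr} G. Frey. Curves with infinitely many points of fixed degree. {\em Israel J. Math.}, 85:79--83, 1994.

\bibitem{GR} S. Gelbart and J. Rogawski. $L$-functions and Fourier--Jacobi coefficients for the unitary group $\U(3)$. {\em Invent. Math.}, 105:445--472, 1991.

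\bibitem{HS} J. Harris and J. Silverman. Bielliptic curves and symmetric products. {\em Proc. Amer. Math. Soc.}, 112:347--356, 1991.

\bibitem{Liu} Y. Liu. Fourier--Jacobi cycles and arithmetic relative trace formula. {\em Camb. J. Math.}, 9:1--147, 2021.

\bibitem{Ma} Yu. I. Manin. The $p$-torsion of elliptic curves is uniformly bounded. {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 33:459--465, 1969.

\bibitem{Mc} C. T. McMullen. Braid groups and Hodge theory. {\em Math. Ann.}, 355:893--946, 2013.

\bibitem{Me} L. Merel. Bornes pour la torsion des courbes elliptiques sur les corps de nombres. {\em Invent. Math.}, 124:437--449, 1996.

\bibitem{Mu} D. Mumford, J. Fogarty and F. Kirwan. {\em Geometric invariant theory}. Third edition, Springer, 1994.

\bibitem{Sh} G. Shimura. Automorphic forms and the periods of abelian varieties. {\em J. Math. Soc. Japan}, 31:561--592, 1979.

\end{thebibliography}

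\end{document}
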